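# Routing k pairs in any digraph with congestion O(log k / log log k)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Randomized rounding turns a fractional routing of k terminal pairs in an n-vertex digraph into an integral one, losing a factor O(log n / log log n) in congestion. We show that n can be replaced by k, in every digraph and in randomized polynomial time. This determines the integrality gap of directed congestion minimization as a function of the number of pairs: it is Θ(log k / log log k). We also obtain a k^{O(1/c)}-approximation for maximum directed disjoint paths with congestion c.

## 1. Introduction

Let G be a digraph with n vertices and k ≥ 3 terminal pairs (s_q, t_q), counted with multiplicity. A *routing* consists of one s_q–t_q path for each q. The *load* of a vertex is the number of paths containing it, and the *congestion* is the maximum load. A *fractional routing* consists of one unit of s_q–t_q flow for each q.

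We study the following question: **if k pairs can be routed fractionally with congestion 1, what integral congestion can be guaranteed in terms of k alone?**

### Previous results

- Raghavan and Thompson [RT] achieve congestion O(log n / log log n). If the flow paths have length at most d, the local lemma gives O(log d / log log d) [LRS].
- In digraphs, the ratio O(log n / log log n) is optimal as a function of n, unless NP has randomized quasi-polynomial-time algorithms [AZ, CGKT].
- For routing as many pairs as possible with congestion c, the best ratio in digraphs is O(c·n^{1/c}) [KS, S], and the hardness is n^{Ω(1/c)} [CGKT].
- In *undirected* graphs, bounds polylogarithmic in k follow from well-linked decompositions and expander embeddings [C, CL]. Chekuri, Shepherd and Weibel [CSW] note that simple randomized rounding gives no bound in terms of k. They record an integer flow-cut gap of polylog(k), due to Chekuri, Khanna and Shepherd, where their Gap-Conjecture predicts O(log k).
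- If a *disjoint integral* routing exists in a digraph, congestion 2 can be found in polynomial time for each fixed k [GKKK]. This does not bound the integrality gap.

For general digraphs I know of no earlier bound o(k) on the gap that is independent of the network.

### New results

For μ, λ > 0 put

$$\operatorname{err}(\mu,\lambda)=1+\sqrt{\mu\lambda}+\frac{\lambda}{\ln(2+\lambda/\mu)},\qquad \operatorname{err}(0,\lambda)=1 .$$

Randomized rounding turns a fractional load f(v) into at most f(v) + O(err(f(v), ln n)). All constants in O(·) below are absolute.

**Theorem 1.** Given a fractional routing of k pairs in a digraph, with loads f(v), one can find in expected polynomial time a routing in which every vertex v has load at most

$$f(v)+O(\operatorname{err}(f(v),\ln k)).$$

**Corollary 2.**

(a) Congestion minimization has a randomized polynomial-time O(log k / log log k)-approximation. This holds for vertex or edge congestion, in directed or undirected graphs. In digraphs the worst-case integrality gap is Θ(log k / log log k).

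(b) Let 0 < ε ≤ 1. If each pair is joined by k^{1+ε} internally disjoint paths, there is a routing in which every vertex is internal to O(1/ε) paths.

(c) If k unit demands in an undirected graph satisfy the cut condition, they can be routed integrally with edge congestion O(log k).

Part (c) gives the order predicted in [CSW] for k unit demands. It does not cover k terminals with unbounded demands.

**Theorem 3.** Let OPT* be the maximum total flow when each pair sends at most one unit and every vertex has capacity 1. For every 0 < ε ≤ 1, a randomized polynomial-time algorithm routes Ω(OPT*/k^ε) pairs in expectation, with congestion O(1/ε).

The hardness results of [CGKT] match Corollary 2(a) up to a constant factor, and Theorem 3 up to a constant in the exponent. Our constants and running times are large, and we do not optimize them.

### Ideas and credit

Our question was suggested by the work of Lopes and Sau [LS] on "disjoint enough" paths. They require the paths to behave only on a vertex set whose size is a parameter. They bypass other vertices and apply Menger's theorem in what remains, obtaining bounds independent of n.

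Our rounding method resembles this. Random paths will need to behave only on poly(k) test vertices, and Menger's theorem will repair them everywhere else. The test vertices come from a theorem of Kratsch and Wahlström, which is itself proved by bypassing vertices.

The difficulty is that Menger's theorem does not respect the pairing of sources and sinks. We first make the instance acyclic (Section 3). We then divide it into poly(k) windows, within which any paths that can be exchanged have the same distribution (Section 4). Permuting those paths is harmless (Section 5).

We use three other known devices. Two of any three paths traverse two common vertices in the same order, as in Bodwin's work on distance preservers [B]. We exchange subpaths by an involution, as in the Lindström–Gessel–Viennot lemma. We also use a variant of the evolving-set coupling of Diaconis and Fill [DF] and Morris and Peres [MP].

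## 2. Tools and the sampling theorem

An (A,B)-*cut* is a vertex set meeting every path from A to B. It may intersect A and B.

**Cut-covering theorem** ([KW, Theorem 3 of the arXiv version]). Let S and T be vertex sets in a digraph, and let r be the minimum size of an (S,T)-cut. There is a vertex set of size O(|S||T|r) that contains a minimum (A,B)-cut for every A ⊆ S and B ⊆ T.

The function err is nondecreasing in both arguments. Directly from its definition,

$$\operatorname{err}(a\mu,a\lambda)\le a\operatorname{err}(\mu,\lambda)\ \ (a\ge1),\qquad \operatorname{err}(k^{-\varepsilon},\ln k)=O(1/\varepsilon)\ \ (0<\varepsilon\le1).\tag{1}$$

If Y is a sum of independent 0/1 variables with mean at most μ, then

$$\Pr[Y\ge\mu+12\operatorname{err}(\mu,\lambda)]\le e^{-\lambda}.\tag{2}$$

This follows from the Chernoff bounds. For λ ≤ 100μ, use Pr[Y ≥ μ+z] ≤ exp(−z²/(2μ+z)) with z = 12√(μλ). Otherwise use Pr[Y ≥ u] ≤ (eμ/u)^u with u = 4λ/ln(λ/μ).

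Sections 3–5 prove the following statement. Section 6 derives the results above from it.

**Theorem 4 (sampling).** Let P_1, …, P_W be shortest paths, not necessarily distinct, in a digraph with positive rational arc lengths ℓ. Partition them into groups of size at most 1/p. Each group independently selects at most one of its paths, each path with probability p. Let μ(v) be p times the number of indices i with v ∈ P_i, and let κ ≥ max(W,2).

There is a randomized polynomial-time algorithm that replaces each selected path by a path with the same ends. With probability at least 1 − 1/κ, over the selection and the algorithm, every vertex v then has load at most μ(v) + O(err(μ(v), ln κ)).

## 3. Making shortest paths acyclic

Suppose that at each vertex v the paths P_i through v are partitioned into nonempty classes, called *bundles*. Let H be the digraph whose vertices are the bundles. For each i and each arc uv of P_i, it has an arc of length ℓ(uv) from the bundle of P_i at u to the bundle of P_i at v. Parallel arcs are kept, so H is the arc-disjoint union of W paths, which we still call P_i.

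**Proposition 5.** In polynomial time one can choose at most two bundles at each vertex, a set F of O(W^25) arcs of H, and a function h on V(H) such that

$$h(Y)-h(X)=\ell(e)\quad\text{for every arc } e=XY \text{ of } H-F.$$

In particular, H − F is acyclic.

### 3.1 Profiles

Let d_i(z) be the distance from the first vertex of P_i to z. Let T be a set of three indices. If d_i(z) is finite for all i ∈ T, the *T-profile* of z is the array

$$\theta_{ij}=d_i(z)-d_j(z)\qquad(i,j\in T).$$

Two T-profiles *agree* if they have the same entry for some i ≠ j.

**Lemma 6.** For i ∈ T, let Q_i be a shortest path with the same ends as P_i. Any two vertices z, z′ lying on all three Q_i have agreeing T-profiles.

*Proof.* Two of the paths, Q_i and Q_j, visit z and z′ in the same order, say z first. Then d_i(z′) − d_i(z) = dist(z,z′) = d_j(z′) − d_j(z). ∎

A vertex z is *attached* to a subpath of P_i from x to y if dist(x,z) + dist(z,y) = dist(x,y).

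Call a T-profile *robust* if there are vertices z_1, …, z_7 with this profile and, for each i ∈ T, pairwise vertex-disjoint subpaths J_{i,1}, …, J_{i,7} of P_i such that z_r is attached to J_{i,r}.

**Lemma 7.** Any two robust T-profiles agree.

*Proof.* Take witnesses z_r, J_{i,r} and z′_r, J′_{i,r}. Fix i. The nonempty intersections J_{i,r} ∩ J′_{i,r′} are disjoint, and each begins at the first vertex of one of the 14 subpaths. So there are at most 14 of them.

Since 3·14 < 49, some pair (r,r′) has J_{i,r} ∩ J′_{i,r′} = ∅ for all three i. In each P_i, replace these two subpaths by equally long walks through z_r and z′_{r′}. Lengths are positive, so the results are shortest paths. Apply Lemma 6. ∎

For each T, *mark* the profile of one common vertex of the three paths, if there is one. Also mark one robust T-profile, if there is one. A witness of robustness is specified by a constant number of vertices, so exhaustive search takes polynomial time.

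Define an infinite undirected graph Γ on {1,…,W} × ℝ. Nodes (i,τ) and (j,τ′) with i ≠ j are adjacent if τ′ − τ = θ_{ij} for a marked profile θ of some triple containing i and j.

The graph Γ is invariant under translation of the second coordinate, and its degrees are at most 2W². Hence a ball of radius 4 has at most B := (2W²+1)⁴ nodes.

### 3.2 Bundles and their lifts

For a vertex v, consider the nodes (i, −d_i(v)) with v ∈ P_i. By Lemma 6 and the marking, any three of them include an adjacent pair. So they induce at most two components in Γ. Take these components as the bundles at v.

Define a digraph H̃ on V(H) × ℝ. For each arc e = XY of H and each real η, it has an arc from (X,η) to (Y, η+ℓ(e)). We call η the *height* of (X,η).

Identify the node (i,τ) of Γ with the *lift* of P_i to H̃ that passes over each v ∈ P_i at height τ + d_i(v). Every arc of H̃ lies on exactly one lift. By construction:

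(∗) The lifts through a vertex of H̃ form a nonempty connected subgraph of Γ that has no three pairwise nonadjacent nodes.

Fix a lift α. Let K_α be the union of the lifts at Γ-distance at most 4 from α. It is a finite acyclic digraph formed by at most B paths.

**Lemma 8.** Let β and γ be at Γ-distance exactly 2 and 4 from α. One can delete at most 90B arcs from K_α so that no weak component meets all of α, β and γ.

*Proof.* Note that α, β, γ are pairwise nonadjacent. Order the vertices of K_α by height, breaking ties arbitrarily. An *interval* is the subgraph induced by a set of consecutive vertices. Each lift forming K_α meets an interval in a subpath, or not at all.

For an interval J and ν ∈ {α,β,γ}, let U_ν be the set of vertices reachable from ν within J. Let D_ν be the set of vertices that can reach ν within J. A *junction* of J is a vertex in all six of these sets.

*Claim: no seven disjoint intervals all have junctions.*

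Consider a junction of J, at height η over the vertex z. Let ν = (j,τ) be one of the three lifts. Within J there is a directed path from a vertex of ν, through the junction, to a vertex of ν. Let its ends lie over x and y.

Heights increase along arcs, so x precedes or equals y on P_j. The projected walk has length d_j(y) − d_j(x) = dist(x,y). Thus z is attached to the subpath of P_j from x to y. Prefixing the walk by P_j up to x gives a shortest path, so

$$d_j(z)=\eta-\tau .$$

Consequently α, β, γ have distinct first coordinates, since equal first coordinates would force equal second coordinates. Let T be the set of these three indices. For any two of the lifts, (j,τ) and (j′,τ′), the T-profile of z has θ_{jj′} = τ′ − τ. This profile does not depend on the junction.

Disjoint intervals give disjoint subpaths of each P_j. Seven disjoint intervals with junctions would therefore make θ robust. By Lemma 7 it would agree with the marked robust profile, so two of α, β, γ would be adjacent. This proves the claim.

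Now repeatedly remove the shortest initial interval that has a junction. This happens at most six times. Split each removed interval into its last vertex and the rest. The rest has no junction by minimality, and a one-vertex interval has none by (∗). Together with the final remainder, this gives a partition into at most 13 intervals without junctions.

Delete all arcs between different intervals. There are at most 12 per lift. Inside each interval, delete every arc with exactly one end in one of the six sets. Within an interval, a lift never leaves U_ν and never enters D_ν, so this removes at most six arcs per lift and interval. In total we delete at most (12 + 78)B arcs.

Each remaining weak component lies in one interval, and is contained in or disjoint from each of that interval's six sets. If it meets ν, it lies in U_ν ∩ D_ν. So a component meeting all three lifts would consist of junctions. ∎

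*Proof of Proposition 5.* Apply Lemma 8 to every α = (i,0) and every admissible pair β, γ. Let F be the projection to H of all deleted arcs. Then |F| ≤ 90WB³ = O(W^25).

The function h exists unless H − F has a closed walk, ignoring directions, of nonzero signed length. Suppose it has one. Repeat the walk forever, and lift it to H̃ starting on some α = (i,0). The heights are unbounded, so the lifted walk leaves the finite graph K_α.

Stop at its first vertex that lies on a lift at Γ-distance at least 4 from α. All arcs used so far belong to lifts at distance at most 3. Hence the stopped walk lies in K_α.

By (∗), the lifts meeting the stopped walk form a connected subgraph of Γ, because consecutive vertices share a lift. This subgraph contains α and a node at distance at least 4. It therefore contains nodes β and γ at distances exactly 2 and 4.

The stopped walk meets α, β and γ, and it avoids all arcs over F. This contradicts Lemma 8. ∎

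## 4. Random paths that rarely change

Deleting F cuts the paths P_i into M = O(W^25) subpaths. Call these *tracks* and number them 1, …, M. Number the bundles 1, …, m in nondecreasing order of h. Let S_t be the set of tracks through bundle t.

An *itinerary* is a sequence of tracks i_0, …, i_m in which i_t = i_{t−1} unless both lie in S_t. It *visits* t if i_{t−1} ∈ S_t. The visited bundles form a directed path in H − F. If i_0 = i_m = σ, this path has the same ends as track σ. By Proposition 5, it also has the same length.

**Observation 9.** Replace each track σ of some P_i by an itinerary from σ to σ, and restore the arcs of P_i in F. The projection to G is a walk with the same ends and length as P_i, so it is a path. In particular, no two of these itineraries visit the same bundle.

### 4.1 Smoothing

**Lemma 10.** One can compute in polynomial time doubly stochastic M × M matrices x_0, …, x_m such that:

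1. x_0 and x_m are the identity;
2. x_t(σ,i) = x_{t−1}(σ,i) whenever i ∉ S_t;
3. for every σ,
$$\sum_{t=1}^m\sum_{i\in S_t}\Bigl(x_t(\sigma,i)-\min_{j\in S_t}x_t(\sigma,j)\Bigr)\le M .$$

*Proof.* The conditions can be written as a linear program, so it suffices to prove feasibility.

Consider all sequences of permutations π_0, …, π_m such that π_0 and π_m are the identity and (π_t(σ))_t is an itinerary for every σ. The constant sequence is one of them. Choose such a sequence uniformly at random, and put x_t(σ,i) = Pr[π_t(σ) = i]. These matrices are doubly stochastic and satisfy conditions 1 and 2.

Say that two itineraries *meet* at t if both visit t. Fix t and distinct i, j ∈ S_t. Suppose that the itineraries on i and j after step t meet again, first at t′ > t. Exchange their entries at times t, …, t′−1.

This gives another valid sequence, in which these two itineraries have the same meeting times as before. So the exchange is an involution. On its domain it interchanges the events π_t(σ) = i and π_t(σ) = j. Therefore

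$$|x_t(\sigma,i)-x_t(\sigma,j)|\le\Pr\bigl[\pi_t(\sigma)\in\{i,j\},\text{ and the itineraries on } i,j \text{ meet for the last time at } t\bigr].$$

Sum over t and over all pairs {i,j} ⊆ S_t. Itinerary σ has at most one last meeting with each other itinerary, so the sum is at most M − 1. This implies condition 3. ∎

### 4.2 Tokens

Fix a track σ and write x_t(i) for x_t(σ,i). Put

$$w_t=\sum_{i\in S_t}x_t(i)=\sum_{i\in S_t}x_{t-1}(i),\qquad u_t=\min_{i\in S_t}x_t(i),\qquad \gamma_t=1-\frac{|S_t|\,u_t}{w_t},$$

with γ_t = 0 if w_t = 0. Lemma 10 says that Σ_t γ_t w_t ≤ M. When γ_t > 0, define a probability distribution on S_t by

$$r_t(j)=\frac{x_t(j)-u_t}{\gamma_t w_t}.$$

*Token σ* has a position i and a set A of tracks containing i. Initially i = σ and A = {σ}. It draws independent 0/1 coins ξ_1, …, ξ_m in advance, with Pr[ξ_t = 1] = γ_t.

At step t, put a = |A ∩ S_t| and s = |S_t|. Exactly one of the following cases applies.

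- **Quiet:** a = 0, or ξ_t = 0 and a = s. Nothing changes.
- **Reset:** a > 0 and ξ_t = 1. If i ∈ S_t, redraw i from r_t. Then, in either case, set A = {i}.
- **Split:** 0 < a < s and ξ_t = 0. If i ∈ S_t, redraw i uniformly from S_t and replace A by A ∪ S_t. If i ∉ S_t, keep i, and replace A by A ∪ S_t with probability a/s and by A ∖ S_t otherwise.

Resets and splits are called *loud* steps.

**Lemma 11.**

(i) Fix A and ξ_t. If the position is uniform on A before step t, then afterwards it is uniform on the new set, conditionally on that set.

(ii) The position after step t has distribution x_t. In particular, the token almost surely follows an itinerary from σ to σ, and it visits t with probability w_t.

(iii) The expected number of loud steps is at most 3M⁴.

*Proof.* (i) Only a split needs checking. For every j ∈ A ∪ S_t, the outcome (A ∪ S_t, j) has probability a/(s|A|). For every j ∈ A ∖ S_t, the outcome (A ∖ S_t, j) has probability (s−a)/(s|A|). This proves (i). By induction, the position is always uniform on A, conditionally on A and all the coins.

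(ii) We use induction on t. Probabilities outside S_t do not change. Let j ∈ S_t, and note that ξ_t is independent of the state before step t.

Given A and ξ_t = 0, the new position is j with probability a/(s|A|), in both the quiet and the split case. Averaging over A gives w_t/s. Given ξ_t = 1, the probability is w_t r_t(j). The total is

$$(1-\gamma_t)\frac{w_t}{s}+\gamma_tw_tr_t(j)=u_t+(x_t(j)-u_t)=x_t(j).$$

(iii) Before step t, uniformity gives w_t ≥ Pr[a > 0]/M. So the expected number of resets is at most Σ_t γ_t M w_t ≤ M².

In a split, the expected new size of A is

$$\frac{a(|A|+s-a)^2+(s-a)(|A|-a)^2}{s|A|}=|A|+\frac{a(s-a)}{|A|}\ge|A|+\frac1M .$$

A reset decreases |A| by at most M, and always |A| ≤ M. Summing the expected changes gives

$$M\ \ge\ \mathbb E[\text{number of splits}]/M-M\cdot M^2 .$$

So the expected number of loud steps is at most M⁴ + 2M² ≤ 3M⁴. ∎

## 5. Proof of Theorem 4

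Make the random selection. Start a token, with independent randomness, for every track of every selected path. Call this the *free process*.

Let Y_t be the number of tokens visiting bundle t in the free process. By Observation 9, each group contributes 0 or 1 to Y_t, and different groups are independent. By Lemma 11(ii) and double stochasticity,

$$\mathbb E\,Y_t=p\sum_\sigma\sum_{i\in S_t}x_{t-1}(\sigma,i)=p|S_t|=:\mu_t .$$

Let λ = C ln κ for a large absolute constant C. Give bundle t the capacity

$$c_t=2+\lceil\mu_t+12\operatorname{err}(\mu_t,\lambda)\rceil .$$

The number of bundles is not bounded in terms of W, so the free process may exceed many of these capacities. We now repair it.

### 5.1 Test sets

For 0 ≤ a < b ≤ m+1, define a network N(a,b) as follows. It has M sources and M sinks for each track, and c_t copies of each bundle t with a < t < b.

For each track, list its set of sources, then the sets of copies of its bundles in order, and then its set of sinks. Add all arcs from each set in this list to the next, labelled by that track.

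A source–sink path in N(a,b) describes an itinerary for the steps a+1, …, b−1.

Let ν = (ν_1, …, ν_M) be nonnegative integers with sum |ν| ≤ M. Let A_ν consist of the first ν_i sources of each track i, and let B_ν consist of the first ν_i sinks of each track i. A *ν-linkage* is a family of |ν| disjoint paths from A_ν to B_ν. Its itineraries visit each bundle t at most c_t times.

**Lemma 12.** There is a set Z(a,b) of O(M⁶) bundles strictly between a and b, independent of ν, with the following property. If Σ_{i∈S_t} ν_i ≤ c_t for all t ∈ Z(a,b), then N(a,b) has a ν-linkage.

*Proof.* Apply the cut-covering theorem to the M² sources and M² sinks. This gives a set Z′ of size O(M⁶). Let Z(a,b) be the set of bundles with a copy in Z′.

Send ν_i paths along each track i, from distinct sources in A_ν to distinct sinks in B_ν. By hypothesis, these paths can use distinct copies of every bundle in Z(a,b). Then no vertex of Z′ lies on two of them.

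So every (A_ν,B_ν)-cut contained in Z′ has size at least |ν|. One such cut is a minimum cut, and Menger's theorem gives the linkage. ∎

The sets Z(a,b) are used only in the analysis.

### 5.2 The repaired process

Divide the process into *rounds*. A round starts after a step a, initially a = 0. Its *public state* consists of the selection, all the coins, a, and the current sets A_σ of all tokens. Its *full state* also includes the positions.

Let b be the first step after a that is loud for some token, with b = m+1 if there is none. The public state determines b.

In the free process, the tokens stay on their tracks during the steps a+1, …, b−1. They then perform step b, and the next round starts. If b = m+1, the process ends instead.

The *repaired process* differs only in the steps a+1, …, b−1. Let ν_i be the number of tokens on track i at the start of the round.

- If N(a,b) has a ν-linkage, compute one by a deterministic algorithm that sees only a, b and ν. For each track, assign the paths starting there to the tokens standing there by an independent uniformly random bijection. Each token follows its path. The sets A_σ do not change.
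- If there is no ν-linkage, the tokens stay on their tracks.

**Lemma 13.** For every r, the full state after r rounds has the same distribution in the two processes. (A process that has ended keeps its final state.)

*Proof.* We prove this by induction, together with the following invariant: given the public state, the vector of positions is uniform on ∏_σ A_σ. Step b preserves the invariant, by Lemma 11(i) and because the tokens perform it independently. So it suffices to show that the repair preserves the uniform distribution on ∏_σ A_σ.

Fix the public state. Call two tracks equivalent if they belong to exactly the same sets A_σ, and call the equivalence classes *cells*.

Every step t with a < t < b is quiet for every token. Thus S_t is contained in or disjoint from each A_σ, so S_t lies in a single cell. The repair therefore keeps every token in its cell. It also preserves ν.

Condition further on ν and on the cell of each token. Let O be the set of all position vectors with these data. Each A_σ is a union of cells, so O ⊆ ∏_σ A_σ. Hence the position vector is uniform on O, and the repair maps O into O.

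The group of permutations of the tokens that preserve their cells acts transitively on O. The repair rule is invariant under renaming tokens. Its output distribution is therefore invariant under this group, and so is uniform on O. ∎

By Lemmas 11(ii) and 13, every token σ almost surely ends on track σ in the repaired process. Observation 9 then gives a path with the correct ends for each selected path. These paths are the output of the algorithm. It needs at most m+1 maximum-flow computations.

### 5.3 The probability of failure

Say that a round *fails* if there is no ν-linkage, or if b ≤ m and Σ_{i∈S_b} ν_i > c_b. If no round of the repaired process fails, every bundle t is visited at most c_t times.

Failure is determined by the full state at the start of the round. By Lemma 13, the expected number of failing rounds is the same in both processes. We bound it in the free process.

Let Z⁺(a,b) be Z(a,b) together with b, if b ≤ m. By Lemma 12, if a round from a to b fails, then Y_t > c_t for some t ∈ Z⁺(a,b).

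The pair (a,b) is random, but two groups suffice to determine it. Let E_g be the set of steps that are loud for some token of group g. Lemma 11(iii) gives 𝔼|E_g| ≤ 3M⁵.

For groups g and g′, possibly equal, let R(g,g′) be the set of pairs of consecutive elements of E_g ∪ E_{g′} ∪ {0, m+1}. Every round (a,b) belongs to some R(g,g′), and 𝔼|R(g,g′)| ≤ 6M⁵ + 1.

Fix g and g′, and condition on all the randomness of these two groups. This fixes R(g,g′) and all the corresponding test sets. The two groups contribute at most 2 to any Y_t. The other groups contribute a sum of independent 0/1 variables with mean at most μ_t. By (2), each tested bundle has Y_t > c_t with conditional probability at most e^{−λ}.

There are at most W nonempty groups. So the expected number of failing rounds is at most

$$W^2\,(6M^5+1)\cdot O(M^6)\cdot e^{-\lambda}.$$

Since M = O(W^25) and κ ≥ max(W,2), this is at most 1/κ when C is large enough.

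Finally, a vertex v has at most two bundles, and their values μ_t sum to μ(v). If no round fails, the load of v is at most

$$\mu(v)+6+24\operatorname{err}(\mu(v),C\ln\kappa)=\mu(v)+O(\operatorname{err}(\mu(v),\ln\kappa)),$$

by (1). This proves Theorem 4. ∎

## 6. Proofs of the main results

**Lemma 14.** Suppose that pair q sends flow of value φ_q ≤ 1, and that the total loads are at most f(v). Let N be a positive integer. In time polynomial in N and the input size, one can find positive arc lengths and, for each q, a list of ⌊Nφ_q⌋ shortest s_q–t_q paths. Each vertex v lies on at most Nf(v) + k of all these paths.

*Proof.* Among the flows with values φ_q and loads at most f, minimize the sum of all vertex loads. Let y_v ≥ 0 be optimal dual multipliers for the load constraints.

By linear programming duality, the optimal flow minimizes Σ_v (1+y_v)·load(v) among all flows with these values, with no load constraints. So commodity q uses only arcs of shortest s_q–t_q paths for the lengths ℓ(uv) = 1 + y_v. Every s_q–t_q path formed from such arcs is shortest.

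Let f_q(v) be the load of commodity q. By the integrality of single-commodity flows, its support contains ⌊Nφ_q⌋ paths from s_q to t_q that use each v at most ⌈Nf_q(v)⌉ times. Sum over q. ∎

**Proof of Theorem 1.** Apply Lemma 14 with φ_q = 1 and N = k². Apply Theorem 4 with one group per pair, p = 1/N and κ = W = k³. Every group selects exactly one path, and μ(v) ≤ f(v) + 1/k. By (1),

$$\operatorname{err}(\mu(v),3\ln k)\le3\operatorname{err}(\max\{f(v),1/k\},\ln k)=O(\operatorname{err}(f(v),\ln k)).$$

Repeat the experiment until no round fails. ∎

**Proof of Theorem 3.** We may assume that some pair is connected, so OPT* ≥ 1. Apply Lemma 14 to an optimal flow, with f = 1 and N = 2k. This gives at least N·OPT* − k ≥ N·OPT*/2 paths and at most 2k² paths. At most 2N of them pass through any vertex.

Put K = ⌈k^ε⌉ ≤ k. Apply Theorem 4 with one group per pair, p = 1/(NK) and κ = 4k². Output nothing if a round fails. Since μ(v) ≤ 2k^{−ε}, the congestion is O(1/ε) by (1).

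The expected number of selected pairs is at least OPT*/(2K). Failures reduce this expectation by at most k/κ ≤ OPT*/(4K). ∎

**Proof of Corollary 2.** Edge loads become vertex loads when each edge is subdivided. An undirected graph is then treated as a digraph with arcs in both directions.

(a) Let C* be the optimal fractional congestion. Any nontrivial routing has congestion at least max(C*,1). By Theorem 1 and (1), we achieve

$$O\bigl(\max(C^*,1)\cdot\operatorname{err}(1,\ln k)\bigr)=O\bigl(\max(C^*,1)\cdot\log k/\log\log k\bigr).$$

The matching lower bound is known; see [LRS, CGKT]. We include the usual tree example. Take a complete d-ary tree of depth d, and form a directed path through its leaves from left to right. For each internal node u, add a new pair (s_u,t_u). For each child of u, add an arc from s_u to the first leaf of the child's subtree, and an arc from the last leaf of that subtree to t_u.

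Sending 1/d of each pair's flow through the leaves of each child gives fractional congestion 1. Every s_u–t_u path contains all the leaves of some child of u. Following such children down from the root, we reach a leaf of load d. There are fewer than d^d pairs, so d = Ω(log k / log log k). For edge congestion, replace each leaf by an arc.

(b) Give each pair private copies of its two terminals, and spread its flow evenly over its internally disjoint paths. Every original vertex then has load at most k^{−ε}. Apply Theorem 1 and (1), identify the copies with the original terminals, and shorten walks to paths.

(c) The cut condition gives a fractional routing with congestion O(log k) [LLR, AR]. Theorem 1 adds O(log k). ∎
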